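\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bits}{\mathbb{F}_2}
\newcommand{\Aut}{\mathop{\mathrm{Aut}}}
\newcommand{\Symm}{\mathop{\mathrm{Symm}}}
\newcommand{\Ind}{\mathop{\mathrm{Ind}}\nolimits}
\newcommand{\arr}{\longrightarrow}
\newcommand{\Wr}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{examp}[theorem]{Example}

\title{Wreath recursions, roots, and torsion subgroups in the automorphism group of the full shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\tableofcontents

\section{Introduction}

The automorphisms of the full shift $\Sigma^\Z$, also called
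reversible cellular automata, form a countable residually finite
group. Its subgroups have been studied since the papers of
G.~Hedlund~\cite{hedlund} and of M.~Boyle, D.~Lind, and
D.~Rudolph~\cite{blr}. It contains all finite groups, the free and free
abelian groups of countable rank~\cite{hedlund,blr}, and the
right-angled Artin groups~\cite{kimroush}. The class of its subgroups
is closed under free products~\cite{salo:note}, and the Tits
alternative fails in it~\cite{salo:tits}. More recently, A.~Callard
and V.~Salo found a distorted element in it~\cite{callardsalo}.

Boyle, Lind, and Rudolph asked in 1988 whether the automorphism group
of a mixing shift of finite type can contain $\Z[1/p]$, and whether it
can contain an element of infinite order that has $n$th roots for
infinitely many $n$, see~\cite[Section~3]{blr}. They showed that the
automorphism group of a minimal subshift may contain all of $\Q$. For
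mixing shifts of finite type $\Q$ is excluded by residual finiteness.

The purpose of this paper is to answer both questions in the
affirmative. We prove that \emph{a subgroup of $\Q$ embeds into the
automorphism group of an infinite mixing shift of finite type if and
only if it is different from $\Q$} (Theorem~\ref{th:rationals}). In
particular, for every prime $p$ there is an automorphism of infinite
order with roots of all orders coprime to $p$.

The same method shows that \emph{every finitely generated group of
bounded automata embeds into the automorphism group of every infinite
mixing shift of finite type} (Theorem~\ref{th:bounded}). This includes
the Grigorchuk, Gupta-Sidki, and Basilica groups. Hence there are
finitely generated infinite torsion groups, and groups of intermediate
growth, consisting of reversible cellular automata on $\{0,1\}^\Z$. We
are not aware of earlier examples of either kind. The proof also embeds
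these groups into the Brin-Thompson group $2V$.

Our use of wreath recursions parallels an idea of R.~Grigorchuk, Y.~Leonov,
V.~Nekrashevych, and V.~Sushchansky~\cite{glns}. Their stencil map
identifies the algebra of column-finite matrices with the algebra of
$d\times d$ matrices over itself. The wreath recursion of a
self-similar group becomes in this way a system of equations inside one
algebra, and its solutions are infinite matrices with a finite
description. We do the same inside a finitely generated group $\Gamma$
of Turing machines, which contains wreath products of itself with
finite groups. A new difficulty is that a machine can look at only a
bounded part of the tape, so it cannot contain a displaced copy of
itself. We therefore conjugate the recursion so that each generator
performs only one letter of a long word, and we make this word compute
its own letters.

Several tools come from earlier work. The passage from Turing machines
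to cellular automata uses the conveyor belts of K.~Kim and
F.~Roush~\cite{kimroush}, in the form given
in~\cite{bks,callardsalo}. The relation between Turing machines and
$2V$ is from~\cite{belkbleak}. We compute with commutators
following~\cite{barrington,benorcleve}, and erase intermediate results
following~\cite{bennett}. The closest work to ours
is~\cite{callardsalo}, where commutator computations on cyclic tapes
are used to shorten powers of a particular machine. Self-simulation by
means of the recursion theorem is due to P.~G\'acs~\cite{gacs} and to
B.~Durand, A.~Romashchenko, and A.~Shen~\cite{drs}. Hierarchies of
reversible simulations appear in~\cite{hochman,zinoviadis}, where one
restricts to a subshift of correctly formed configurations. Here the
relations have to hold on all configurations.

The method needs a recursion that can be spread along a line. It does
not decide the question of Kim and Roush whether the Heisenberg group
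embeds into the automorphism group of a full shift.

\section{Cellular automata and Turing machines}

\subsection{Automorphisms of the shift}

Let $\Sigma$ be a finite alphabet. We denote by $\Aut(\Sigma^\Z)$ the
group of homeomorphisms of $\Sigma^\Z$ commuting with the shift. The
automorphism group of a subshift is defined in the same way. The
following result of~\cite{kimroush} allows us to choose the alphabet
freely.

\begin{theorem}[Kim, Roush]
\label{th:kimroush}
For every finite $\Sigma$, the group $\Aut(\Sigma^\Z)$ embeds into the
automorphism group of every infinite mixing shift of finite type, in
particular into $\Aut(\{0,1\}^\Z)$.
\end{theorem}

All groups in this paper act from the left.

\subsection{The group $\Gamma$}

For even $L\ge 2$ let
\[\Omega_L=\bits^4\times\bits^{\Z/L\Z}\times\Z,\]
and let $\Omega$ be the disjoint union of the sets $\Omega_L$. A
\emph{configuration} $(z, x, k)\in\Omega_L$ consists of the \emph{head}
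$z=z_0z_1z_2z_3$, the cyclic \emph{tape} $x=x_0x_1\ldots x_{L-1}$, and
the \emph{displacement} $k$. We call $z_1, z_2, z_3$ the \emph{work
bits}. The rotation $\sigma$ of the tape is given by
$(\sigma x)_j=x_{j+1}$.

\begin{defi}
A \emph{gate} is a permutation of $\Omega$ that flips a chosen one of
the five bits $z_0, z_1, z_2, z_3, x_0$ if the other four have
prescribed values, and does nothing otherwise. The \emph{move} $\mu$
interchanges
\[(0000, x, k)\longleftrightarrow(0001, \sigma x, k+1)\]
for all $x$ and $k$, and fixes the other configurations. We denote by
$E$ the finite set consisting of the gates and $\mu$, and by $\Gamma$
the group generated by $E$.
\end{defi}

All elements of $E$ are involutions and preserve the sets $\Omega_L$.
The gates generate all permutations of the 32 values of $(z, x_0)$,
since they are the transpositions along the edges of a cube.

\begin{examp}
\label{ex:t}
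Conjugating $\mu$ by permutations of the head, we can replace $0000$
and $0001$ by any two different values. Take the product of the eight
such conjugates for the pairs $(0z_1z_2z_3, 1z_1z_2z_3)$, and then flip
$z_0$. We get the element $t\in\Gamma$ given by
\[t(z, x, k)=\left\{\begin{array}{ll}(z, \sigma x, k+1) & \text{if
$z_0=0$,}\\ (z, \sigma^{-1}x, k-1) & \text{if $z_0=1$.}\end{array}\right.\]
\end{examp}

\begin{defi}
Let $\Gamma_0$ be the normal subgroup of the elements of $\Gamma$ that
act trivially on $\Omega_L$ for all sufficiently large $L$. A
homomorphism $\rho:G\arr\Gamma$ is a \emph{strict embedding} if
$\rho^{-1}(\Gamma_0)$ is trivial.
\end{defi}

\subsection{Conveyor belts}

Recall that $2V$ is the group of homeomorphisms of
$\{0,1\}^\omega\times\{0,1\}^\omega$ that are locally of the form
$(v_1\xi_1, v_2\xi_2)\mapsto(v_1'\xi_1, v_2'\xi_2)$ for finite words
$v_i, v_i'$, see~\cite{brin}.

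\begin{proposition}
\label{pr:belts}
If $G$ has a strict embedding into $\Gamma$, then $G$ embeds into the
automorphism group of every infinite mixing shift of finite type, and
into $2V$.
\end{proposition}

\begin{proof}
By Theorem~\ref{th:kimroush}, it is enough to find homomorphisms from
$\Gamma$ to some $\Aut(\Sigma^\Z)$ and to $2V$ with kernels contained
in $\Gamma_0$. Let
\[\Sigma=\bits^2\times\bigl(\{>, <\}\sqcup(\bits^4\times\{\uparrow,
\downarrow\})\bigr).\]
Thus a cell holds an upper bit, a lower bit, and either an arrow or a
head pointing to one of the two bits. The \emph{zone} of a head in a
point of $\Sigma^\Z$ consists of its cell, the maximal run of cells
with $>$ immediately to its left, and the maximal run of cells with $<$
immediately to its right. Different zones are disjoint. Read the upper
bits of a zone from left to right and the lower bits from right to
left, turning at the ends of the zone. A zone of $l$ cells becomes in
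this way a cyclic tape of length $2l$, where $x_0$ is the bit to which
the head points.

Let $e\in E$ act in all zones simultaneously. A gate acts on the head
and on $x_0$. The move changes the head as prescribed and carries it
one step forward or backward along the tape. The arrows of the zone are
then rewritten so that they point to the head again. The same rule
makes sense in infinite zones. Cells outside the zones are not changed.

This operation preserves the zones. Indeed, the cell immediately to the
left of a zone does not carry $>$. It either belongs to no zone and is
not changed, or it is the right end of another zone and so never gets
the symbol $>$. The argument on the right is the same. We get an
involution $\hat e$ defined by a local rule, so
$\hat e\in\Aut(\Sigma^\Z)$.

The action on a zone of $l$ cells is the action on $\Omega_{2l}$ with
the displacement reduced modulo $2l$. The points with only finite zones
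are dense in $\Sigma^\Z$, hence $e\mapsto\hat e$ extends to a
homomorphism of $\Gamma$. A word of length $m$ changes the displacement
by at most $m$. So, if it is in the kernel, it acts trivially on
$\Omega_L$ for all $L>m$.

The generators also act on $\bits^4\times\bits^\Z$. They become
elements of $2V$ if we write $(z, x)$ as the pair
$(x_{-1}x_{-2}\ldots,\ zx_0x_1\ldots)$. A word of length $m$ rewrites
$z$ and $x_{-m}\ldots x_m$, and shifts the tape by an amount depending
only on these bits. It acts trivially on $\bits^4\times\bits^\Z$ if and
only if this amount is always zero and the bits are always restored.
The same condition is equivalent to triviality on $\Omega_L$, for any
$L>2m+1$. We get a homomorphism $\Gamma\arr 2V$ with kernel $\Gamma_0$.
\end{proof}

\section{Self-similarity of $\Gamma$}

\subsection{Rooted trees and wreath products}

Let $X$ be a finite alphabet, $|X|\ge 2$, and let $X^*$ be the rooted
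tree of finite words over $X$. The \emph{section} $g|_v$ of an
automorphism $g$ of $X^*$ is defined by $g(vu)=g(v)g|_v(u)$. We denote
by $\Aut(X^{[n]})$ the group of permutations of $X^n$ induced by
automorphisms of the tree.

Consider the wreath product
\[\Wr_n=\Aut(X^{[n]})\ltimes\Gamma^{X^n}.\]
An element $g=\pi f$, where $\pi\in\Aut(X^{[n]})$ and
$f:X^n\arr\Gamma$, acts on $X^n\times\Omega$ by
\[g(u, \omega)=(\pi(u), f(u)\omega).\]
We call $f(u)$ the \emph{coordinate} of $g$ at $u$. If
$\gamma\in\Gamma^{X^n}$, then the coordinate of $\gamma g\gamma^{-1}$
at $u$ is
\begin{equation}
\label{eq:gauge}
\gamma(\pi(u))f(u)\gamma(u)^{-1}.
\end{equation}

The \emph{labels} of $g$ along $u=u_1\ldots u_n$ are defined as
follows. For $1\le j\le n$, the label $\ell_j(g, u)\in\Symm(X)$ is the
permutation that $\pi$ applies to the letter following
$u_1\ldots u_{j-1}$. We put $\ell_{n+1}(g, u)=f(u)$.

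\subsection{The maps $\Theta_n$}

Fix an even number $r\ge|X|$, and encode the letters of $X$ by
different standard basis vectors of $\bits^r$. Let
$[u]\in\bits^{rn}$ be the code of $u\in X^n$. Put
\[W=2^{\lceil\sqrt n\rceil},\qquad N=W^3+rn+6.\]
Note that $N$ is even, and that $W$ grows faster than any polynomial in
$n$. Whenever we use $\Theta_n$, we assume that $n$ is so large that
$W\ge 16$ and $N\le 2W^3$.

A configuration is \emph{admissible} if it is of the form
\begin{equation}
\label{eq:admissible}
(z,\ 11\,0^{W^3}\,[u]\,q\,y,\ k),
\end{equation}
where $z_0=0$, $u\in X^n$, $q\in\bits^4$, and $y$ is a non-empty word.
Then $y$ starts at position $N$, and $(q, y, k)\in\Omega_{L-N}$.

\begin{defi}
For $g\in\Wr_n$, let $\Theta_n(g)$ be the permutation of $\Omega$ that
acts on the configuration~\eqref{eq:admissible} by applying $g$ to
$(u, (q, y, k))$, and fixes all non-admissible configurations.
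\end{defi}

The map $\Theta_n$ is our analog of the inverse of the stencil map.
Writing a prefix on the tape plays the role of the creation operators
of~\cite{glns}. The next lemma is immediate from the definition.

\begin{lemma}
\label{lem:theta}
The map $\Theta_n$ is an injective homomorphism. The permutation
$\Theta_n(\pi f)$ is trivial on $\Omega_L$ for all sufficiently large
$L$ if and only if $\pi=1$ and $f(u)\in\Gamma_0$ for all $u$.
\end{lemma}

We will show that $\Theta_n$ takes values in $\Gamma$, and that
elements with easily computable labels are mapped to elements of length
much smaller than $2^n$.

\subsection{Short words}

A \emph{straight-line program} is a list of definitions of words over
$E$. Each word is defined as the empty word, a letter, the product of
two earlier words, or the reversal (i.e., the inverse) of an earlier
word. The program \emph{represents} its last word. Given a program and
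a number $h$ in binary, one can find the $h$th letter of this word in
polynomial time: compute the lengths of all words of the list, and
descend through the definitions.

\begin{defi}
A family of words, depending on $n$ and possibly on other parameters,
is \emph{short} if the words have length $2^{O(\sqrt n)}$, and
straight-line programs for them can be computed from $n$ and the
parameters in time polynomial in $n$. Both bounds are uniform in the
parameters.
\end{defi}

Shortness is preserved by inversion, by products of polynomially many
members of a short family, and by substitution of fixed words for the
letters. It is also preserved by raising to given powers of size
$2^{O(\sqrt n)}$, by repeated squaring. For instance, the powers $t^j$
for $|j|\le N$ are short.

Denote by $\Omega^+$ the set of configurations such that $z_0=0$ and
$L>N$. It contains all admissible configurations, and it is invariant
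under $t$. A word \emph{realizes} a permutation of $\Omega^+$ if it
leaves $\Omega^+$ invariant and acts on it by this permutation. Nothing
is required on the complement.

\begin{lemma}
\label{lem:threebits}
Every permutation of the values of at most three bits chosen among
$z_1, z_2, z_3, x_0, \ldots, x_N$ is realized by a short word.
\end{lemma}

\begin{proof}
If $s$ exchanges a work bit $z_i$ with $x_0$, then $t^{-j}st^j$
realizes the exchange of $z_i$ with $x_j$. Exchange the chosen tape
bits with work bits that were not chosen, apply a permutation of the
work bits, and exchange back.
\end{proof}

\subsection{Tests}

A \emph{test} is a function $P:\Omega\arr\bits$ depending only on $z_0$
and on the tape (including its length). For different
$i, j\in\{1, 2, 3\}$, let $T_{ij}(P)$ be the permutation of $\Omega$
that adds $z_jP$ to $z_i$. The six permutations $T_{ij}(P)$ are
conjugate by permutations of the work bits. They multiply as elementary
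matrices:
\begin{equation}
\label{eq:elementary}
T_{ij}(P)T_{ij}(P')=T_{ij}(P+P'),\qquad
[T_{12}(P), T_{23}(P')]=T_{13}(PP').
\end{equation}
If $g$ is a power of $t$, or the flip $\nu$ of the bit $x_0$, then
\begin{equation}
\label{eq:shifttest}
g^{-1}T_{ij}(P)g=T_{ij}(P\circ g).
\end{equation}
The product of $T_{13}(P)$ with its conjugate by the flip of $z_3$ adds
$P$ to $z_1$. We denote it by $T_1(P)$.

We say that $P$ is \emph{short} if $T_{13}(P)$ is equal to a short word
on the whole of $\Omega$.

\begin{examp}
\label{ex:tests}
Let $\beta_{j, c}$ be the indicator of the condition ``$z_0=0$ and
$x_j=c$'', where the index $j$ is read modulo $L$. The permutation
$T_{13}(\beta_{0, c})$ is a product of gates, and
$\beta_{j, c}=\beta_{0, c}\circ t^j$. Hence $\beta_{j, c}$ is short for
$0\le j\le N$. So is the test
\[\eta_j=\beta_{j, 1}+\beta_{j, 1}\circ\nu.\]
It is the indicator of the condition ``$z_0=0$ and $L$ divides $j$'',
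since flipping $x_0$ changes $x_j$ exactly when $L$ divides $j$.
\end{examp}

\begin{lemma}
\label{lem:guard}
Let $D$ be the indicator of the set of configurations in $\Omega^+$
whose tape starts with $110^{W^3}$. Then $D$ is short.
\end{lemma}

\begin{proof}
Put $Z_0=\beta_{0, 0}$ and $Z_{m+1}=Z_m\cdot(Z_m\circ t^{2^m})$. Then
$Z_m$ is the indicator of ``$z_0=0$ and $x_j=0$ for $0\le j<2^m$''.
Formulas~\eqref{eq:elementary} and~\eqref{eq:shifttest} give words for
$T_{13}(Z_m)$ whose lengths satisfy $l_{m+1}\le 4l_m+O(2^m)$, so that
$l_m=O(4^m)$. Each step adds $O(m+1)$ lines to the straight-line
program. It follows that the test
\[D'=\beta_{0, 1}\beta_{1, 1}\cdot(Z_{3\lceil\sqrt n\rceil}\circ t^2)\]
is short.

If $D'=1$, then the cyclic tape contains a one and $W^3$ consecutive
zeros, hence $L>W^3\ge N/2$. Such a number $L$ divides
$j\in\{W^3+1, \ldots, N\}$ only if $L=j$. Consequently,
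\[D=D'+D'\cdot\sum_{j=W^3+1}^N\eta_j.\]
The sum has $rn+6$ terms, so $D$ is short.
\end{proof}

\subsection{Elementary elements}

For $S\subset X^n$, denote by $P_S$ the indicator of the set of
admissible configurations~\eqref{eq:admissible} with $u\in S$. We call
the following elements of $\Wr_n$ \emph{elementary with condition $S$}.
\begin{enumerate}
\item For $e\in E$, the element of $\Gamma^{X^n}$ equal to $e$ on $S$
and to $1$ outside $S$.
\item For a position $j$ and two letters of $X$, the permutation that
transposes these letters at position $j$ in the words of $S$. Here
membership in $S$ must depend only on the first $j-1$ letters.
\end{enumerate}

\begin{lemma}
\label{lem:elementary}
If $g$ is elementary with condition $S$, then $\Theta_n(g)$ is a
product of a bounded number of factors, each of which is $T_{13}(P_S)$
or a short word. The form of the product and the short words do not
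depend on $S$.
\end{lemma}

\begin{proof}
Let $c$ be an involution of $\Omega^+$ that acts only on $(x, k)$,
independently of the head. Suppose that a word $C$ realizes the
permutation ``apply $c$ if $z_1=1$''. Let $P$ be a test that vanishes
outside $\Omega^+$ and is $c$-invariant. Then
\begin{equation}
\label{eq:control}
C^{-1}T_1(P)CT_1(P)
\end{equation}
acts as $c$ on the set $\{P=1\}$, and trivially on the rest of
$\Omega$. Indeed, both sets are invariant under all four factors. On
the second set $T_1(P)$ is trivial. On the first one exactly one of
$C$ and $C^{-1}$ finds $z_1=1$. It remains to choose $c$, $P$, and a
short $C$ in each case.

If $g$ transposes two letters at position $j$, then $c$ exchanges the
corresponding two bits of the code of $u_j$, and $P=P_S$. The word $C$
is given by Lemma~\ref{lem:threebits}.

If $g$ corresponds to a gate, then $c$ flips one of the bits
$x_{N-4}, \ldots, x_N$, which hold $q$ and $y_0$. The test $P$ is the
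product of $P_S$ with the tests of Example~\ref{ex:tests} prescribing
the other four bits. Again $C$ is given by Lemma~\ref{lem:threebits}.

If $g$ corresponds to $\mu$, then we take
$P=P_S\beta_{N-4, 0}\beta_{N-3, 0}\beta_{N-2, 0}$ and
\[c:(v\,0\,y,\ k)\longleftrightarrow(v\,1\,\sigma(y),\ k+1),\qquad
|v|=N-1.\]
Let $J_0$ realize the exchange of $x_0$ and $x_1$ under the condition
$z_3=0$, and put $J_i=t^{-i}J_0t^i$. The word
\[J=J_0J_1\cdots J_{N-1}=(J_0t^{-1})^Nt^N\]
is short. On $\Omega^+$ it does nothing if $z_3=1$. If $z_3=0$, it
replaces a tape $v'y_0y_1\ldots$, where $|v'|=N$, by $y_0v'y_1\ldots$.
Let $\mu'$ be the product of the two conjugates of $\mu$ interchanging
\[(01z_20, x, k)\longleftrightarrow(01z_21, \sigma x, k+1),\qquad
z_2\in\bits.\]
Since $\sigma(y_0v'y_1\ldots)=v'\sigma(y)$, the word $J^{-1}\mu'J$
realizes the involution
\[(01z_20,\ v'y,\ k)\longleftrightarrow(01z_21,\ v'\sigma(y),\ k+1).\]
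Its conjugate by the exchange of $z_3$ and $x_{N-1}$ is the required
word $C$.
\end{proof}

Every $g=\pi f\in\Wr_n$ can be written as
\begin{equation}
\label{eq:tableau}
g=\pi_1\pi_2\cdots\pi_nf,
\end{equation}
where $\pi_j$ applies $\ell_j(g, u)$ to the $j$th letter of $u$ and
keeps the other letters. Each factor is the product of its restrictions
to the sets
\[S(j, \delta)=\{u\in X^n\;:\;\ell_j(g, u)=\delta\}.\]
Writing $\delta$ as a product of transpositions (if $j\le n$) or of
elements of $E$ (if $j=n+1$), we write each restriction as a product of
elementary elements with condition $S(j, \delta)$.

\begin{proposition}
\label{pr:image}
We have $\Theta_n(\Wr_n)\le\Gamma$.
\end{proposition}

\begin{proof}
Every $P_S$ is a sum of products of $D$ with tests $\beta_{j, c}$.
Hence $T_{13}(P_S)\in\Gamma$, by~\eqref{eq:elementary}. Now apply
Lemma~\ref{lem:elementary} and the decomposition above.
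\end{proof}

\begin{corollary}
\label{cor:iota}
For every finite set $Y$ there is an injective homomorphism
$\iota:\Symm(Y)\ltimes\Gamma^Y\arr\Gamma$ such that
$\iota^{-1}(\Gamma_0)=\Gamma_0^Y$.
\end{corollary}

\begin{proof}
We may assume that $|Y|\ge 2$. Take $X=Y$, and restrict one of the maps
$\Theta_n$ to the elements that change only the first letter and whose
coordinates depend only on the first letter.
\end{proof}

\section{Solving wreath recursions in $\Gamma$}

In this section we fix $X$, a finite index set $I$, and a finite set
$\Delta\subset\Gamma$.

\subsection{Elements with computable labels}

A \emph{query} is a tuple $(i, j, \delta, v)$, where $i\in I$,
$1\le j\le n+1$, $\delta\in\Symm(X)\sqcup\Delta$, and
$v\in\bits^{rn}$. We write it as a binary string of length $O(n)$: a
self-delimiting code of $(i, j, \delta)$ followed by $v$. The machines
in the next definition are ordinary Turing machines, not necessarily
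reversible.

\begin{defi}
Let $g_{i, n}\in\Wr_n$, for $i\in I$ and $n\ge 1$, have coordinates in
$\Delta$. A Turing machine $M$ \emph{describes} this family if it runs
in polynomial time, and accepts a query $(i, j, \delta, v)$ if and only
if $v=[u]$ for some $u\in X^n$ such that $\ell_j(g_{i, n}, u)=\delta$.
\end{defi}

\begin{proposition}
\label{pr:compile}
There is an algorithm that, given the text of a Turing machine $M$, an
index $i\in I$, and $n$, produces a straight-line program for a word
$c(M, i, n)$ with the following properties.
\begin{enumerate}
\item For every fixed $M$, the algorithm runs in time polynomial in
$n$, and $c(M, i, n)$ has length $2^{O(\sqrt n)}$.
\item If $M$ describes a family $(g_{i, n})$, then $c(M, i, n)$ is
equal in $\Gamma$ to $\Theta_n(g_{i, n})$ for all $i$ and all
sufficiently large $n$.
\end{enumerate}
\end{proposition}

It is important that the first property holds for every $M$. The
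algorithm reads the text of $M$, but never runs it.

\begin{proof}
Decomposition~\eqref{eq:tableau} writes $g_{i, n}$ as a product of
$O(n)$ elementary elements. We let $\delta$ run through all possible
labels, so that only the conditions $S=S(j, \delta)$ depend on the
family. By Lemma~\ref{lem:elementary}, it is enough to construct from
$M, i, j, \delta, n$ a word that is short for fixed $M$, and is equal
to $T_{13}(P_S)$ in the situation of the second property.

Convert $M$, with polynomial slowdown, to a machine with one two-sided
tape, which halts only on its starting cell and does not change after
halting. The \emph{content} of a cell is its symbol, together with the
state if the head is there. The content at the next moment is a
function $R$ of the contents of the cell and of its two neighbors.
Encode the contents by binary strings, so that the blank cell is
encoded by zeros and one designated bit marks the accepting state.

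Choose a Boolean circuit for $R$. Let $\kappa=\kappa(M)$ be large
enough that a block of $\kappa$ bits holds a code and all intermediate
values of the circuit. Divide the part $x_2\ldots x_{W^3+1}$ of our
tape into consecutive blocks $b_0, b_1, \ldots$ of $\kappa$ bits. We
will use fewer than $W^2$ of them, and view them as rows of $W$ blocks.
We assume that $\kappa\le W$ and that the queries are shorter than
$W/4$. For the finitely many $n$ for which this or our standing
assumption on $n$ fails, the algorithm returns the empty word.

Let $V_0$ be a word that, on zero blocks, writes into the first row the
initial configuration of $M$ on the query $(i, j, \delta, v)$, starting
at $b_{W/2}$. Here $v$ is the string of $rn$ bits following
$x_{W^3+1}$. This takes $O(n)$ operations, each of which flips a bit or
adds a bit of $v$ to a bit. So $V_0$ is short, by
Lemma~\ref{lem:threebits}.

Let $V_1$ be a word that evaluates the circuit on the codes in
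$b_0, b_1, b_2$ and writes the results into $b_{W+1}$, provided that
this block was zero. This takes a bounded number of operations, each of
which adds to a bit of $b_{W+1}$ a constant, another bit, or a product
of two other bits. So $V_1$ is short. The conjugate
$t^{-\kappa a}V_1t^{\kappa a}$ computes $b_{a+W+1}$ from
$b_a, b_{a+1}, b_{a+2}$. Apply $V_0$ and then these conjugates for
$a=0, 1, \ldots, m-1$, where $m=W^2/4$. We get the short word
\[V=t^{-\kappa m}(t^\kappa V_1)^mV_0.\]
It realizes a permutation of $\Omega^+$ that acts only on the tape,
independently of the head.

Let $x_s$ be the designated bit of the block $b_{W^2/4+W/2}$. The word
\[U=V^{-1}T_{23}(\beta_{s, 1})V\]
leaves $\Omega^+$ invariant, and acts on it as $T_{23}(P')$, where $P'$
is the value of $x_s$ after application of $V$. The test $D$ vanishes
outside $\Omega^+$. Therefore the short word $[T_{12}(D), U]$ is equal
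to $T_{13}(DP')$ on the whole of $\Omega$.

Suppose now that $M$ describes $(g_{i, n})$. If $n$ is large, then it
halts on all queries with $v\in\bits^{rn}$ in fewer than $W/4$ steps.
Consider a configuration with $D=1$, so that all blocks are initially
zero. The computation of $M$ never reaches the first two or the last
two cells of a row. Hence the joints between the rows have no effect,
and the rows number $0, 1, \ldots, W/4$ written by $V$ are consecutive
configurations of $M$. So $P'=1$ if and only if $M$ accepts
$(i, j, \delta, v)$. This means that $DP'=P_S$.
\end{proof}

\subsection{A fixed point theorem}

\begin{defi}
A \emph{rule} assigns to every $i\in I$, every $n\ge 1$, and every word
$w$ over $E$ an element $\lambda_{i, n}(w)\in\Wr_n$ with coordinates in
$\Delta$. We require that the labels $\ell_j(\lambda_{i, n}(w), u)$ be
computable in polynomial time from $i, j, u$, and a straight-line
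program for $w$.
\end{defi}

Note that $\lambda_{i, n}(w)$ depends on the word $w$, and not only on
its value in $\Gamma$.

\begin{theorem}
\label{th:fixedpoint}
Let $\lambda$ be a rule, let $\varepsilon_1, \ldots, \varepsilon_s$ be
endomorphisms of $\Gamma$, and let $i_1, \ldots, i_s\in I$. Let
$m_n=an+1$ for an integer $a\ge 0$. Then there exist $n_0$ and words
$w_n$, $n\ge n_0$, such that $|w_n|<2^n$ and the equalities
\begin{equation}
\label{eq:fixedpoint}
w_n=\left(\prod_{l=1}^s\varepsilon_l\bigl(\Theta_{n+1}(\lambda_{i_l,
n+1}(w_{n+1}))\bigr)\right)^{m_n}
\end{equation}
hold in $\Gamma$ for all $n\ge n_0$.
\end{theorem}

\begin{proof}
Represent each $\varepsilon_l$ by a substitution of words for the
letters of $E$. For an arbitrary Turing machine $M$ put
\[w(M, n)=\left(\prod_{l=1}^s\varepsilon_l(c(M, i_l,
n+1))\right)^{m_n}.\]
By the first part of Proposition~\ref{pr:compile}, one algorithm
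produces straight-line programs for all these words. For every fixed
$M$ it runs in time polynomial in $n$, and $|w(M, n)|=2^{O(\sqrt n)}$.

Consider the following procedure, whose input is the text of a machine
$M$ and a query $(i, j, \delta, v)$. It rejects unless $v=[u]$ for some
$n$ and $u\in X^n$. Otherwise it computes the program for $w(M, n)$,
and accepts if and only if
\[\ell_j(\lambda_{i, n}(w(M, n)), u)=\delta.\]
For every fixed $M$ this takes time polynomial in the length of the
query.

By Kleene's recursion theorem, in the form proved
in~\cite[Section~6.1]{sipser}, there is a machine $M$ that first writes
its own text next to its input, and then runs this procedure on them.
The first stage only prints a fixed string and rearranges the input, so
$M$ runs in polynomial time. Put $w_n=w(M, n)$. Then $M$ describes the
family $\lambda_{i, n}(w_n)$. By the second part of
Proposition~\ref{pr:compile},
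\[c(M, i, n+1)=\Theta_{n+1}(\lambda_{i, n+1}(w_{n+1}))\]
for all large $n$, which gives~\eqref{eq:fixedpoint}. We also have
$|w_n|<2^n$ for all large $n$.
\end{proof}

In the applications we number the letters of a word $w$ from the
right. We denote by $e_h(w)$ the $h$th letter, and set $e_h(w)=1$ if
$h>|w|$. Let
\[w^{(h)}=e_h(w)\cdots e_2(w)e_1(w).\]
Thus $w^{(0)}=1$, and $w^{(h)}=w$ for $h\ge|w|$.

\section{Groups of cellular automata}

\subsection{The adding machine and subgroups of $\Q$}

Let $p$ be a prime. Denote by $\Z_{(p)}$ the additive group of
rational numbers with denominators coprime to $p$.

\begin{proposition}
\label{pr:localization}
The group $\Z_{(p)}$ has a strict embedding into $\Gamma$.
\end{proposition}

\begin{proof}
Let $X=\{0, \ldots, p-1\}$. Identify $u\in X^n$ with the number
$\sum u_jp^{j-1}\in\{0, \ldots, p^n-1\}$. Let $\lambda_n(w)\in\Wr_n$
act on $X^n$ as the adding machine $u\mapsto u+1\pmod{p^n}$. Let its
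coordinate be $e_{u+1}(w)$ at $u<p^n-1$, and $1$ at $u=p^n-1$. This is
a rule with one index and $\Delta=E\cup\{1\}$. Put $m_n=pn+1$.
Theorem~\ref{th:fixedpoint} gives words $w_n$ such that $|w_n|<2^n$ and
\begin{equation}
\label{eq:roots}
w_n=\Theta_{n+1}(\lambda_{n+1}(w_{n+1}))^{m_n},\qquad n\ge n_0.
\end{equation}

Let $C=\frac 1m\Z$, where $m$ is coprime to $p$, and let
$\chi:C\arr\Gamma$ be a homomorphism. For $c\in C$ and $u\in X^n$ there
is a unique $u'\in X^n$ such that $u+c-u'\in p^nC$. The formula
\[\Ind_n\chi(c)(u, \omega)=\left(u',\
\chi\left(\frac{u+c-u'}{p^n}\right)\omega\right)\]
defines a homomorphism $\Ind_n\chi:C\arr\Wr_n$. The element
$\Ind_n\chi(1)$ is the adding machine with coordinates
$(1, \ldots, 1, \chi(1))$. Define $\gamma_n\in\Gamma^{X^n}$ by
$\gamma_n(u)=w_n^{(u)}$. We have $\gamma_n(p^n-1)=w_n$,
so~\eqref{eq:gauge} implies that
\begin{equation}
\label{eq:spread}
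\gamma_n\Ind_n\chi(1)\gamma_n^{-1}=\lambda_n(w_n)\quad\text{whenever
$\chi(1)=w_n$.}
\end{equation}

If $\chi:C\arr\Gamma$ satisfies $\chi(1)=w_{n+1}$, define a
homomorphism $\mathcal{I}_n\chi:\frac 1{m_n}C\arr\Gamma$ by
\[\mathcal{I}_n\chi(c)=\Theta_{n+1}\left(\gamma_{n+1}
\Ind_{n+1}\chi(m_nc)\gamma_{n+1}^{-1}\right).\]
Its values are in $\Gamma$ by Proposition~\ref{pr:image}.
By~\eqref{eq:roots} and~\eqref{eq:spread}, we have
$\mathcal{I}_n\chi(1)=w_n$. If $\chi'$ extends $\chi$, then
$\mathcal{I}_n\chi'$ extends $\mathcal{I}_n\chi$.

Let $\chi_k:\Z\arr\Gamma$ map $1$ to $w_k$. Then
$\mathcal{I}_k\chi_{k+1}$ extends $\chi_k$. It follows that each of the
homomorphisms
\[\mathcal{I}_{n_0}\mathcal{I}_{n_0+1}\cdots\mathcal{I}_{k-1}\chi_k:
\frac 1{m_{n_0}\cdots m_{k-1}}\Z\arr\Gamma\]
extends the previous one. Every integer coprime to $p$ divides $m_n$
for infinitely many $n$, so the union of their domains is $\Z_{(p)}$.
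We get a homomorphism $\Z_{(p)}\arr\Gamma$ mapping $1$ to $w_{n_0}$.

Every non-zero subgroup of $\Q$ contains a positive integer. So it
remains to show that no positive power of $w_{n_0}$ belongs to
$\Gamma_0$. Suppose that $w_n^j\in\Gamma_0$ for some $j>0$.
By~\eqref{eq:roots}, \eqref{eq:spread}, and Lemma~\ref{lem:theta}, the
number $j'=jm_n/p^{n+1}$ is an integer, and
$w_{n+1}^{j'}\in\Gamma_0$. The $p$-adic valuation of $j'$ is smaller
than that of $j$. Repeating this step, we get a contradiction.
\end{proof}

\begin{theorem}
\label{th:rationals}
A subgroup of $\Q$ embeds into the automorphism group of an infinite
mixing shift of finite type if and only if it is different from $\Q$.
\end{theorem}

\begin{proof}
The automorphism group is residually finite, since it acts on the
finite sets of points of a given period, and the periodic points are
dense. Hence it does not contain $\Q$.

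Let $H$ be a non-zero proper subgroup of $\Q$. After rescaling, we may
assume that $1\in H$. If the $p$-adic valuation is unbounded from below
on $H$, then $H$ contains $\Z[1/p]$. This cannot happen for all primes,
since the groups $\Z[1/p]$ generate $\Q$. Hence $p^kH\le\Z_{(p)}$ for
some $p$ and $k$. Now apply Propositions~\ref{pr:localization}
and~\ref{pr:belts}.
\end{proof}

We get the following answers to the questions of Boyle, Lind, and
Rudolph.

\begin{corollary}
Let $p$ be a prime. The automorphism group of every infinite mixing
shift of finite type contains $\Z[1/p]$. It also contains an element of
infinite order that has an $n$th root for every $n$ coprime to $p$.
\end{corollary}

The prime $p$ cannot be dropped from the second statement: in a
residually finite group only the identity has roots of all orders.

\subsection{Groups generated by rooted and directed automorphisms}

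Fix a letter $o\in X$. Let $A$ be a finite group of automorphisms of
$X^*$ that change only the first letter. Let $B$ be a finite group of
automorphisms of $X^*$ such that
\begin{equation}
\label{eq:directed}
b(o)=o,\qquad b|_o\in B,\qquad b|_x\in A\quad\text{for $x\ne o$},
\end{equation}
for all $b\in B$. Let $G=\langle A, B\rangle$, and let $F=A*B$ be the
free product.

The wreath recursion $g\mapsto\pi(g|_x)_{x\in X}$, where $\pi$ is the
action of $g$ on $X$, defines homomorphisms from $A$ and from $B$ to
$\Symm(X)\ltimes F^X$. They extend to $F$. In this way we get sections
$g|_v\in F$ for all $g\in F$ and $v\in X^*$. They satisfy
$(g_1g_2)|_v=g_1|_{g_2(v)}g_2|_v$, and they project to the usual
sections in $G$. The next lemma is the usual contraction argument.

\begin{lemma}
\label{lem:contraction}
If $g\in F$ acts trivially on $X^*$, then $g|_v=1$ in $F$ for all
sufficiently long words $v$.
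\end{lemma}

\begin{proof}
Suppose that $g$ is a product of elements of $A\cup B$, of which $m$
are taken from $B$. Then $g|_x$, for $x\in X$, is a product of at most
$m$ elements of $A\cup B$. After merging the adjacent factors from $B$,
at most $\lceil m/2\rceil$ of them remain. Hence on some level all
sections have $m\le 1$, and on all later levels they belong to
$A\cup B$. These sections act trivially on $X^*$, while $A$ and $B$ act
faithfully.
\end{proof}

We use the well known projection of the level $X^n$ onto a segment by
the Gray code, compare~\cite{amirvirag}. For $u\in X^n$, let $s_j=0$ if
$u_j=o$, and $s_j=1$ otherwise. Let $h_j\in\{0, 1\}$ be the parity of
$s_j+\cdots+s_n$, and put
\[h(u)=\sum_{j=1}^nh_j2^{j-1}.\]

\begin{lemma}
\label{lem:height}
We have $h(o^n)=0$, and $h(o^{n-1}x)=2^n-1$ for $x\ne o$. If
$g\in A\cup B$ and $u\in X^n$, then $|h(g(u))-h(u)|\le 1$. Moreover,
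$g|_u=1$ unless $g\in B$ and $u\in o^{n-1}X$.
\end{lemma}

\begin{proof}
The first and the last statements follow from the definitions. An
element of $A$ can change only $s_1$, hence only $h_1$. Let $g\in B$,
and let $j$ be the first index such that $s_j=1$. If there is no such
index, or if $j=n$, then $g$ changes none of the $s_i$. Otherwise it
can change only $s_{j+1}$. This flips the digits
$h_1, \ldots, h_{j+1}$. Since $h_1=\cdots=h_j\ne h_{j+1}$, the number
$h(u)$ changes by one.
\end{proof}

\begin{proposition}
\label{pr:directed}
The group $G$ has a strict embedding into $\Gamma$.
\end{proposition}

\begin{proof}
Choose $m$ such that $A$ and $B$ act faithfully on $X^m$. Let $K$ be
the image of $F$ in $\Symm(X^m)$, and let $\bar g\in K$ be the image of
$g\in F$. Let $K$ act on itself by left multiplication, and let
$\iota:K\ltimes\Gamma^K\arr\Gamma$ be given by
Corollary~\ref{cor:iota}. For a word $w$, define a homomorphism
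$\rho_w:F\arr\Gamma$ by
\[\rho_w(a)=w^{-1}\iota(\bar a)w\quad(a\in A),\qquad
\rho_w(b)=\iota(\bar b)\quad(b\in B).\]

We start with the rule. Let $I=A\sqcup B$ and $\Delta=E\cup\iota(K)$.
For $g\in I$, let $\lambda_{g, n}(w)$ act on $X^n$ as $g$, and let its
coordinate at $u$ be
\[\left\{\begin{array}{ll}
\iota(\overline{g|_u}) & \text{if $g\in B$ and $u\in o^{n-1}X$,}\\
e_{\max(h(u), h(g(u)))}(w) & \text{if $h(g(u))\ne h(u)$,}\\
1 & \text{otherwise.}\end{array}\right.\]
The first two cases exclude each other, and all labels are computable
in polynomial time.

Suppose that $|w|<2^n$. Consider the homomorphism
$\Ind_n\rho_w:F\arr\Wr_n$ given by
\[\Ind_n\rho_w(g)(u, \omega)=(g(u), \rho_w(g|_u)\omega),\]
and put $\gamma(u)=w^{(h(u))}$. Then
\begin{equation}
\label{eq:spreadtwo}
\gamma\Ind_n\rho_w(g)\gamma^{-1}=\lambda_{g, n}(w)\quad\text{for all
$g\in I$.}
\end{equation}
Let us check this using~\eqref{eq:gauge} and Lemma~\ref{lem:height}. If
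$g\in B$ and $u=o^n$, then $g|_u\in B$ and $\gamma(g(u))=\gamma(u)=1$.
If $g\in B$ and $u=o^{n-1}x$ for $x\ne o$, then $g|_u\in A$ and
$\gamma(g(u))=\gamma(u)=w$. In both cases the coordinate is
$\iota(\overline{g|_u})$. In all other cases $g|_u=1$, and the
coordinate is $w^{(h(g(u)))}(w^{(h(u))})^{-1}$. It agrees with the
rule, since the letters are involutions.

Next we show how to bring a homomorphism $\tau:F\arr\Gamma$ to the form
$\rho_w$. Define $\tilde\tau:F\arr K\ltimes\Gamma^K$ by
\[\tilde\tau(g)(l, \omega)=(\bar gl, \tau(g)\omega),\qquad l\in K.\]
For $C\in\{A, B\}$, choose representatives of the orbits of the free
action of $C$ on $K$. Let $c_C(l)\in C$ be the element that takes the
representative of the orbit of $l$ to $l$, and put
$f_C(l)=\tau(c_C(l))$. Since $c_C(\bar gl)=gc_C(l)$ for $g\in C$, we
have
\[\tilde\tau(g)=f_C\bar gf_C^{-1}\quad\text{for all $g\in C$.}\]
Consequently, $\iota(f_B)^{-1}\iota(\tilde\tau(g))\iota(f_B)=\rho_{w'}(g)$
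for all $g\in F$, where
\begin{equation}
\label{eq:newword}
w'=\iota(f_A^{-1}f_B)=\prod_{l\in K}\iota_l\bigl(\tau(c_A(l)^{-1})\bigr)\,
\iota_l\bigl(\tau(c_B(l))\bigr).
\end{equation}
Here $\iota_l:\Gamma\arr\Gamma$ is the restriction of $\iota$ to the
factor of $\Gamma^K$ with index $l$.

The product~\eqref{eq:newword} involves only fixed endomorphisms of
$\Gamma$ and values of $\tau$ on fixed elements of $I$. So we can apply
Theorem~\ref{th:fixedpoint} to it, with $m_n=1$. Taking into
account~\eqref{eq:spreadtwo}, we get words $w_n$, $n\ge n_0$, with the
following property. The homomorphism $\rho_{w_n}$ is conjugate in
$\Gamma$ to $\iota\circ\tilde\tau_n$, where $\tau_n$ is conjugate in
$\Gamma$ to $\Theta_{n+1}\circ\Ind_{n+1}\rho_{w_{n+1}}$. We may assume
that $n_0\ge m$.

Let $H$ be one of the normal subgroups $\{1\}$ and $\Gamma_0$, and put
$R_n=\rho_{w_n}^{-1}(H)$. By Corollary~\ref{cor:iota} and
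Lemma~\ref{lem:theta}, we have $g\in R_n$ if and only if $g$ acts
trivially on $X^{n+1}$ and $g|_u\in R_{n+1}$ for all $u\in X^{n+1}$.
(The condition $\bar g=1$ follows from the first of these.) Let $k>n_0$
and $d_k=(n_0+1)+(n_0+2)+\cdots+k$. We get by induction
\[R_{n_0}=\{g\in F\;:\;\text{$g(v)=v$ and $g|_v\in R_k$ for all
$v\in X^{d_k}$}\}.\]
Since $k$ is arbitrary, $R_{n_0}$ is contained in the kernel of
$F\arr G$. Lemma~\ref{lem:contraction} gives the opposite inclusion.
Thus both $\ker\rho_{w_{n_0}}$ and $\rho_{w_{n_0}}^{-1}(\Gamma_0)$ are
equal to the kernel of $F\arr G$, and $\rho_{w_{n_0}}$ induces a strict
embedding of $G$.
\end{proof}

\subsection{Bounded automata}

An automorphism $g$ of $X^*$ is a \emph{bounded automaton} if it has
finitely many different sections, and the number of words $v\in X^n$
with $g|_v\ne 1$ is bounded independently of $n$, see~\cite{sidki}.

The \emph{mother group} $\mathfrak{M}(X)$ is generated by two finite
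groups. The first one is $A=\Symm(X)$, acting on the first letter. The
second one is the group $B$ of all automorphisms $b$ such that
$b(o)=o$, $b|_o=b$, and $b|_x\in A$ for $x\ne o$. We need the following
result, see~\cite[Theorem~3.3]{bkn}.

\begin{theorem}[Bartholdi, Kaimanovich, Nekrashevych]
\label{th:bkn}
Every finitely generated group of bounded automata over $X$ embeds into
$\Symm(Y)\ltimes\mathfrak{M}(Y)^Y$, where $Y=X^m$ for some $m$.
\end{theorem}

\begin{theorem}
\label{th:bounded}
Every finitely generated group of bounded automata embeds into the
automorphism group of every infinite mixing shift of finite type, and
into $2V$.
\end{theorem}

\begin{proof}
Let $Y$ be as in Theorem~\ref{th:bkn}. By
Proposition~\ref{pr:directed}, there is a strict embedding
$\mathfrak{M}(Y)\arr\Gamma$. Apply it in every coordinate, and compose
with the map of Corollary~\ref{cor:iota}. We get a strict embedding of
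$\Symm(Y)\ltimes\mathfrak{M}(Y)^Y$ into $\Gamma$. It remains to use
Proposition~\ref{pr:belts}.
\end{proof}

\begin{examp}
The Grigorchuk group is generated by the transposition $a$ of the first
letter of binary words, and by
\[b=(a, c),\qquad c=(a, d),\qquad d=(1, b).\]
Proposition~\ref{pr:directed} applies to it directly, with $o=1$,
$A=\{1, a\}$, and $B=\{1, b, c, d\}$. It is an infinite
$2$-group~\cite{grigorchuk:80} of intermediate
growth~\cite{grigorchuk:84}. Hence $\Aut(\{0, 1\}^\Z)$ has a finitely
generated infinite torsion subgroup of intermediate growth.
\end{examp}

\begin{examp}
For an odd prime $p$, the Gupta-Sidki group~\cite{guptasidki} is
generated by a cyclic permutation $a$ of the first letter of words over
a $p$-letter alphabet, and by $b=(a, a^{-1}, 1, \ldots, 1, b)$. Here
$A=\langle a\rangle$ and $B=\langle b\rangle$. Together with the
previous example, this shows that $\Aut(\{0, 1\}^\Z)$ contains a
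finitely generated infinite $p$-group for every prime $p$.
\end{examp}

\begin{examp}
The Basilica group is generated by two bounded automata. It is
amenable~\cite{bartholdivirag}, but it cannot be obtained from groups
of subexponential growth by extensions and direct
limits~\cite{grigorchukzuk}. By Theorem~\ref{th:bounded}, it is also a
group of reversible cellular automata.
\end{examp}

\end{document}
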